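# A global attractor for the defocusing NLS with a potential, without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the defocusing intercritical Schrödinger equation with an arbitrary real Schwartz potential and arbitrary $H^1$ data. For $d\ge5$, every solution minus a free wave converges in $H^1$ to one compact set, independent of the solution. Tao proved this for radial solutions when $d\ge11$, conjectured it for $d\ge5$, and asked for a non-radial version. We show that the statement fails for $d=3,4$, but that an attractor of bounded energy still exists there. We also prove that all solutions scatter for every nonnegative radial potential, however strongly it traps.

## 1. Introduction

Throughout, $d\ge3$, $1+\frac4d<p<1+\frac4{d-2}$, and $V\in\mathcal S(\mathbb R^d)$ is real. We consider

$$iu_t+\Delta u=Vu+|u|^{p-1}u=:N(u).\tag{1.1}$$

A *solution* is a global solution in $C(\mathbb R;H^1)$. It conserves

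$$M(u)=\int|u|^2,\qquad E(u)=\int\tfrac12|\nabla u|^2+\tfrac12V|u|^2+\tfrac1{p+1}|u|^{p+1}.$$

### Previous results

Answering a question of Weinstein, Tao [T3] proved the following for $d\ge11$ and $V\in C_c^\infty$. There is a compact set $K\subset H^1$ such that every radial solution, of any size, satisfies $\operatorname{dist}_{H^1}(u(t)-e^{it\Delta}u_+,K)\to0$ for some $u_+$. In [T3, §5] he indicates that the argument should extend to $d\ge7$, and states his belief that the theorem holds for all $d\ge5$. He also expects a non-radial counterpart, at least in high dimension. To our knowledge both problems have remained open.

Other large-data decompositions have bounds that depend on the solution.

- For $d\ge5$, there are attractors depending on an $H^1$ bound [T2, T3], and localization results for radial solutions [SW2].
- For $d=3$, radial solutions are treated in [T1, LiS].
- Without symmetry, Soffer and Wu [SW1] construct the free part of the solution. Their control of the remainder requires a spatially localized or charge-transfer interaction.
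- For $d=1$, Soffer and Stewart [SS] confine the energy of the remainder to $|x|\le t^{1/3+}$.

Finer results are known at small mass; see [MMS].

Large-data scattering for (1.1) and its one-dimensional analogues is known for repulsive potentials, $x\cdot\nabla V\le0$ [Ho, BV, La1, Di, DZ]. It is also known when the non-repulsive part is small [Car], and for certain sums of two repulsive potentials [La2]. See [LS] for a recent discussion of this restriction.

### New results

For every solution, the weak $H^1$ limits
$$u_\pm=\operatorname*{w-lim}_{t\to\pm\infty}e^{-it\Delta}u(t)$$
exist (Lemma 2.1). Define the flow-invariant sets
$$\mathcal K=\{u(0):u_+=u_-=0\},\qquad \mathcal K_\mu=\mathcal K\cap\{M\le\mu\},$$
and the energy norm $\|f\|_X=\|\nabla f\|_2+\|f\|_{p+1}$.

**Theorem 1.** *No symmetry, sign or spectral condition is imposed in (a) and (b).*

*(a) If $d\ge5$, then $\mathcal K$ is compact in $H^1$, and every solution satisfies*
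$$\operatorname{dist}_{H^1}\big(u(t)-e^{it\Delta}u_+,\mathcal K\big)\to0\qquad(t\to+\infty).$$

*(b) If $d\ge3$, then $\mathcal K$ is bounded in $X$, each $\mathcal K_\mu$ is compact in $X$, and every solution satisfies*
$$\operatorname{dist}_{X}\big(u(t)-e^{it\Delta}u_+,\mathcal K_{M(u)}\big)\to0\qquad(t\to+\infty).$$
*Moreover, $\big|E(u)-\frac12\|\nabla u_+\|_2^2\big|\le C(d,p,V)$.*

*(c) If $d\in\{3,4\}$ and $-\Delta+V$ has a negative eigenvalue, then $\mathcal K$ contains standing waves of arbitrarily large mass. No bounded subset of $L^2$ then has the attraction property in (a), whichever free wave is subtracted.*

Part (a) settles both of Tao's problems, and (c) shows that $d\ge5$ is optimal. Part (b) includes the cubic equation in $\mathbb R^3$: all but a universally bounded amount of energy leaves as a free wave.

**Theorem 2.** *Let $d\ge3$. Suppose there is $W\in\mathcal S(\mathbb R)$, nonnegative on $[0,\infty)$, such that*
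$$\partial_rV(x)\le W'(|x|)\qquad(x\ne0).\tag{1.2}$$
*Then every solution scatters: $\|u(t)-e^{it\Delta}u_\pm\|_{H^1}\to0$ as $t\to\pm\infty$. In particular, $\mathcal K=\{0\}$.*

The case $W=0$ is the repulsive one. Every radial $V\ge0$ satisfies (1.2), and the data need not be radial. An example is $V=\Lambda|x|^2e^{-|x|^2}$ with arbitrary $\Lambda>0$, which traps an open set of classical trajectories.

We do not claim that $\mathcal K$ consists only of standing waves. For $d=3,4$, we do not claim $L^2$ convergence in Theorem 1(b).

### Method

We start from the idea of D'Ancona and Zanni [DZ], who adapt the Kenig–Merle scheme [KM] to equations without translation invariance, following [Ho, BV, La1]. A profile escaping to spatial infinity solves the constant-coefficient equation, whose scattering theory eliminates it. What remains is compact with no translation parameter, so truncated virial identities apply.

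Here non-scattering solutions really exist, so we apply this idea to every solution rather than to a minimal counterexample (§3). Three further ingredients are needed.

1. An exterior Strichartz estimate, which yields compactness for all $d\ge3$ (§§4–5).
2. Tao's virial weights $|x|^2$ and $|x|^4$, with the time average taken before the truncation is removed (§6). This eliminates the need for spatial decay rates, which caused the restriction $d\ge11$.
3. A Morawetz weight built from a zero-energy solution of $-\partial_r^2+W$ (§8).

## 2. Preliminaries

Put $2^*=\frac{2d}{d-2}$, $2_*=\frac{2d}{d+2}$ and $q_c=\frac{d(p-1)}2\in(2,2^*)$. The letter $A$ denotes a bound for $\sup_t\|u(t)\|_{H^1}$, and $N(t)$ means $N(u(t))$. We use the following standard results.

**(S1)** The group $e^{it\Delta}$ satisfies the Strichartz estimates, including the endpoint $L^2_tL^{2^*}_x$ with forcing in $L^2_tL^{2_*}_x$ [KT]. If $V\ge0$, so does $e^{it(\Delta-V)}$. Indeed, there are then no eigenvalues and no zero resonance, so the dispersive estimate of [JSS] holds.

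**(S2)** Equation (1.1) is globally well posed in $H^1$, with uniqueness in $L^\infty_{\rm loc}H^1$. Solutions are bounded in $H^1$. They satisfy $\|u\|_{L^q(I;W^{1,r})}\le C_A$ for admissible $(q,r)$ and $|I|\le1$ [Caz, Chapters 4 and 6].

**(S3)** If $V=0$, every solution scatters in $H^1$ [GV].

**(S4)** If $f_n$ is bounded in $H^1$ and $\sup_y\|f_n\|_{L^2(B(y,1))}\to0$, then $f_n\to0$ in $L^q$ for $2<q<2^*$ [Li].

We also use two elementary facts about $f\in H^1$. First, $\|e^{it\Delta}f\|_q\to0$ as $|t|\to\infty$ for $2<q<2^*$. Second, $(e^{it_n\Delta}f)(x_n+\cdot)\rightharpoonup0$ if $|t_n|+|x_n|\to\infty$.

Hölder's inequality and the decay of $V$ give, for $\rho\ge0$,

$$\|\nabla N(u)\|_{L^{2_*}(|x|\ge\rho)}\le p\|u\|^{p-1}_{L^{q_c}(|x|\ge\rho)}\|\nabla u\|_{L^{2^*}(|x|\ge\rho)}+\frac{C_A}{1+\rho}.\tag{2.1}$$

For $|I|\le1$ and some $\theta=\theta(d,p)>0$, we have

$$\|\nabla N\|_{L^2(I;L^{2_*})}\le C_A,\qquad \Big\|\int_Ie^{-is\Delta}\nabla N(s)\,ds\Big\|_2\le C_A|I|^\theta.\tag{2.2}$$

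The first bound follows from (2.1) and (S2). For the second, take the admissible pair $(q,r)$ with $r=p+1$, so that $q>2$. Apply Strichartz, using $\|\nabla(Vu)\|_{L^1_IL^2}\le C_A|I|$ and
$$\|\nabla(|u|^{p-1}u)\|_{L^{q'}_IL^{r'}}\le p|I|^{1-2/q}\|u\|_{L^\infty L^r}^{p-1}\|\nabla u\|_{L^q_IL^r}.$$

Finally, set
$$m=\max(1,2/p),\qquad \sigma=d\big(\tfrac1m-\tfrac12\big)=\tfrac d2\min(1,p-1).$$
Then $\|N(t)\|_m\le C_A$ and $\|e^{is\Delta}\|_{L^m\to L^{m'}}\le C|s|^{-\sigma}$. We always have $\sigma>1$, and $\sigma>2$ when $d\ge5$.

**Lemma 2.1.** *The limits $u_\pm$ exist. For $t\in\mathbb R$, $T>0$ and $\psi\in\mathcal S$,*

$$\big|\langle u(t\pm T),e^{\pm iT\Delta}\psi\rangle-\langle e^{it\Delta}u_\pm,\psi\rangle\big|\le C_AT^{1-\sigma}\|\psi\|_m.\tag{2.3}$$

*Moreover, weakly in $H^1$,*

$$v_\pm(t):=u(t)-e^{it\Delta}u_\pm=\lim_{T\to\infty}\ \pm i\int_0^Te^{\mp is\Delta}N(t\pm s)\,ds.\tag{2.4}$$

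*Proof.* The derivative of $s\mapsto\langle u(t+s),e^{is\Delta}\psi\rangle$ has modulus
$$|\langle N(t+s),e^{is\Delta}\psi\rangle|\le C_A|s|^{-\sigma}\|\psi\|_m.$$
Together with the $H^1$ bound, this gives the limits and (2.3). By Duhamel's formula, the expression under the limit in (2.4) equals $u(t)-e^{\mp iT\Delta}u(t\pm T)$. ∎

**Lemma 2.2.** *Let $u_n$ be solutions with a common bound $A$. Let $t_n\in\mathbb R$, and suppose either $x_n\equiv0$ or $|x_n|\to\infty$. Along a subsequence,*
$$u_n(t_n+t,x_n+\cdot)\rightharpoonup U(t)\quad\text{in }H^1\text{ for every }t.$$
*Here $U$ solves (1.1) in the first case, and (1.1) with $V=0$ in the second. For either sign, if $(e^{it_n\Delta}u_{n,\pm})(x_n+\cdot)\rightharpoonup0$, then $U_\pm=0$.*

*Proof.* The translates are bounded in $L^\infty H^1\cap W^{1,\infty}H^{-1}$, so Arzelà–Ascoli gives the weak limits. By Rellich's theorem, convergence holds in $L^{p+1}_{\rm loc}$ for every $t$. We may therefore pass to the limit in the equation. By uniqueness in (S2), $U$ is a solution in our sense.

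Apply (2.3) to $u_n$ at time $t_n$, with test function $\psi(\cdot-x_n)$. In the limit,
$$|\langle U(\pm T),e^{\pm iT\Delta}\psi\rangle|\le C_AT^{1-\sigma}\|\psi\|_m.$$
Let $T\to\infty$. ∎

## 3. No profile escapes to infinity

In §§3–5, fix $A>0$ and $f_\pm\in H^1$. Let $\mathcal F=\mathcal F(A,f_+,f_-)$ be the family of solutions bounded by $A$ with $u_\pm=f_\pm$. Constants may depend on $\mathcal F$ unless stated otherwise. Every solution lies in such a family, and the choice $f_\pm=0$ will handle $\mathcal K$.

**Proposition 3.1.** *We have*
$$\lim_{R\to\infty}\ \sup_{u\in\mathcal F}\ \sup_{t\in\mathbb R}\|u(t)\|_{L^{q_c}(|x|\ge R)}=0.$$

*Proof.* Suppose not. Applying (S4) to smooth exterior cutoffs, we find $u_n\in\mathcal F$, $t_n\in\mathbb R$ and $|x_n|\to\infty$ with $\|u_n(t_n)\|_{L^2(B(x_n,1))}\ge c>0$.

Lemma 2.2 gives a solution $U$ of the equation with $V=0$. By Rellich's theorem, $U(0)\ne0$. Since $(e^{it_n\Delta}f_+)(x_n+\cdot)\rightharpoonup0$, we have $U_+=0$. But (S3) and conservation of mass give $\|U(0)\|_2=\|U_+\|_2$, a contradiction. ∎

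## 4. An exterior Strichartz estimate

We use an incoming/outgoing decomposition in the spirit of Enss [En]; see also [T1, SW2]. Outgoing waves are estimated from the future, and incoming waves from the past.

Fix a radial $\varphi\in C_c^\infty$ with $1_{|\xi|\le1}\le\varphi\le1_{|\xi|\le2}$. Choose a finite set $\Theta\subset S^{d-1}$ and a smooth partition of unity $(\chi_e)_{e\in\Theta}$ on $\mathbb R^d\setminus\{0\}$. We take each $\chi_e$ homogeneous of degree zero and supported where $\big|\xi/|\xi|-e\big|\le\frac12$. For $\rho\ge1$, define
$$P_\rho=\varphi(\rho^{1/2}D),\qquad \Pi_{e,\rho}=\chi_e(D)(1-P_\rho),\qquad \Omega^\pm_{e,\rho}=\{|x|\ge\rho,\ \pm x\cdot e\ge0\}.$$
Then $1=P_\rho+\sum_e\Pi_{e,\rho}$. By Mikhlin's theorem, $\Pi_{e,\rho}$ is bounded on $L^2$ and $L^{2^*}$, uniformly in $\rho$.

**Lemma 4.1.** *Let $\rho\ge1$, $s\ge0$ and $q\in\{2,2^*\}$. If $G$ is supported in $\{|y|\le\frac18(\rho+s^{2/3})\}$, then*
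$$\|\Pi_{e,\rho}e^{\mp is\Delta}G\|_{L^q(\Omega^\pm_{e,\rho})}\le C_d\,\rho^{-1}(1+s)^{-2}\|G\|_{2_*}.$$

*Proof.* We treat the upper sign. The other follows on replacing $(x,y)$ by $(-x,-y)$.

Put $\lambda=\rho^{-1/2}$ and $L=\rho+\lambda s$. If $\rho\le s^{2/3}$, then $\lambda s\ge s^{2/3}$. Hence
$$L\ge\max(\rho,s^{2/3}),\qquad \lambda L\ge L^{1/2},\qquad \operatorname{supp}G\subset\{|y|\le L/4\}.$$

The operator is the sum, over $\nu=2^j\lambda$ with $j\ge1$, of the operators with kernels
$$K_\nu(x,y)=(2\pi)^{-d}\int e^{i(x-y)\cdot\xi+is|\xi|^2}\chi_e(\xi)\big(\varphi(\xi/\nu)-\varphi(2\xi/\nu)\big)\,d\xi.$$
Let $x\in\Omega^+_{e,\rho}$ and $y\in\operatorname{supp}G$. On the support of the integrand, $x\cdot\xi\ge-\frac12|x||\xi|$ and $|\xi|\ge\nu/2$. Therefore
$$|x-y+2s\xi|\ge\tfrac12(|x|+2s|\xi|)-\tfrac L4\ge\tfrac14(|x|+\nu s).$$

Substitute $\xi=\nu\zeta$. The phase becomes $\nu(|x|+\nu s)\Psi(\zeta)$, where $|\nabla\Psi|\ge\frac14$ and the derivatives of $\Psi$ are uniformly bounded on the support. Integration by parts gives
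$$|K_\nu(x,y)|\le C_k\nu^{d-k}(|x|+\nu s)^{-k}.$$

Take $k=d+8$. The $L^q(|x|\ge\rho)$ norm of $(|x|+\nu s)^{-k}$ is at most $CL^{d/2-k}$, and $\|G\|_1\le CL^{d/2}\|G\|_{2_*}$. Summing over $\nu$, we obtain the bound
$$C(\lambda L)^{-8}\|G\|_{2_*}\le CL^{-4}\|G\|_{2_*}.$$
Finally, $L^4\ge\rho\max(1,s^2)$. ∎

**Proposition 4.2.** *For all $u\in\mathcal F$, $t_0\in\mathbb R$ and $0<\kappa\le1$,*
$$\Big(\int_{\mathbb R}\|\nabla u(t)\|^2_{L^{2^*}(|x|\ge\kappa|t-t_0|^{2/3})}\,dt\Big)^{1/2}\le\frac C\kappa.$$

*Proof.* Write $\rho_\kappa(t)=\kappa|t-t_0|^{2/3}$, and note that

$$\|(1+\rho_\kappa)^{-1}\|_{L^2(\mathbb R)}=C\kappa^{-3/4}.\tag{4.1}$$

Fix a compact interval $J=[T_-,T_+]$. Let $Z(\kappa)$ be the left side of the claim with $\mathbb R$ replaced by $J$. By (S2), $\sup_\kappa Z(\kappa)<\infty$.

Let $\eta>0$, to be chosen in terms of $d$ and $p$. By Proposition 3.1, there is $R_0\ge1$ such that $\|u(t)\|^{p-1}_{L^{q_c}(|x|\ge R_0)}\le\eta$ for all $u\in\mathcal F$ and all $t$. Split
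$$\nabla N=G_{\rm out}+G_{\rm in},\qquad G_{\rm out}(s)=1_{|y|\ge\max(R_0,\,\rho_{\kappa/8}(s))}\nabla N(s).$$
By (2.1) and (4.1),

$$\|G_{\rm out}\|_{L^2(J;L^{2_*})}\le p\eta Z(\kappa/8)+C\kappa^{-3/4}.\tag{4.2}$$

Duhamel's formula from either endpoint of $J$ reads

$$\nabla u(t)=z_\pm(t)-i\int_{T_\pm}^te^{i(t-s)\Delta}G_{\rm in}(s)\,ds,\tag{4.3}$$

where
$$z_\pm(t)=e^{i(t-T_\pm)\Delta}\nabla u(T_\pm)-i\int_{T_\pm}^te^{i(t-s)\Delta}G_{\rm out}(s)\,ds.$$
The endpoint Strichartz estimate gives

$$\|z_\pm\|_{L^2(J;L^{2^*})}\le C_d\big(A+\|G_{\rm out}\|_{L^2(J;L^{2_*})}\big).\tag{4.4}$$

The times with $\rho_\kappa(t)\le8R_0$ form an interval of length $2(8R_0/\kappa)^{3/2}$. By (S2), they contribute at most $C(R_0/\kappa)^{3/4}$ to $Z(\kappa)$.

Consider any other $t\in J$, and put $\rho=\rho_\kappa(t)$. Bernstein's inequality gives $\|P_\rho\nabla u(t)\|_{2^*}\le CA/\rho$. Since $R_0\le\rho/8$ and $\rho_\kappa(s)\le\rho+|t-s|^{2/3}$,
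$$\operatorname{supp}G_{\rm in}(s)\subset\{|y|\le\tfrac18(\rho+|t-s|^{2/3})\}.$$

To estimate $\Pi_{e,\rho}\nabla u(t)$ on $\Omega^\pm_{e,\rho}$, use (4.3) with the same sign. By Lemma 4.1 and (2.2), the integral term contributes at most
$$C\rho^{-1}\int_{\mathbb R}(1+|t-s|)^{-2}\|\nabla N(s)\|_{2_*}\,ds\le C\rho^{-1}.$$
Summing over $e$ and both signs,
$$\|\nabla u(t)\|_{L^{2^*}(|x|\ge\rho)}\le C\rho^{-1}+C_d\big(\|z_+(t)\|_{2^*}+\|z_-(t)\|_{2^*}\big).$$

Taking $L^2$ norms in $t$ and using (4.1), (4.2) and (4.4), we get
$$Z(\kappa)\le C_1\kappa^{-3/4}+C_0\eta Z(\kappa/8).$$
Here $C_0$ depends only on $d$ and $p$. The constant $C_1$ depends on $R_0$, but not on $u$, $t_0$, $J$ or $\kappa$.

Choose $\eta=1/(16C_0)$. The finite number $Y=\sup_{0<\kappa\le1}\kappa Z(\kappa)$ then satisfies $Y\le C_1+Y/2$. Thus $Y\le2C_1$. Let $J$ increase to $\mathbb R$. ∎

## 5. Compactness

**Proposition 5.1.** *The set $\{v_+(t):u\in\mathcal F,\ t\ge0\}$ is precompact in $X$. If $d\ge5$, it is precompact in $H^1$.*

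*Proof. Step 1: the gradients are tight.* Define
$$\varepsilon(R)=\sup_{u\in\mathcal F,\ t\in\mathbb R}\big\|1_{|y|\ge(R+|s-t|^{2/3})/8}\nabla N(s,y)\big\|_{L^2_sL^{2_*}_y}.$$
By (2.1), Proposition 3.1, and Proposition 4.2 with $\kappa=1/8$, we have $\varepsilon(R)\to0$ as $R\to\infty$.

Differentiate (2.4), and split $\nabla N(t\pm s)$ at $|y|=(R+s^{2/3})/8$. Apply Strichartz to the outer part. Apply Lemma 4.1 and (2.2) to the inner part. The bounds are uniform in $T$, so weak lower semicontinuity gives

$$\|\Pi_{e,R}\nabla v_\pm(t)\|_{L^2(\Omega^\pm_{e,R})}\le C\varepsilon(R)+CR^{-1}.\tag{5.1}$$

Next, for every $G\in L^2$,

$$\lim_{R\to\infty}\ \sup_{t\ge0}\|\Pi_{e,R}e^{it\Delta}G\|_{L^2(\Omega^-_{e,R})}=0.\tag{5.2}$$

This follows from Lemma 4.1 if $G\in C_c^\infty$, and by density in general.

Since $v_+(t)=v_-(t)+e^{it\Delta}(f_--f_+)$, estimates (5.1) and (5.2) control $\Pi_{e,R}\nabla v_+$ on both sets $\Omega^\pm_{e,R}$. Also, $\|P_R\nabla v_+\|_2\le CAR^{-1/2}$. Hence

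$$\lim_{R\to\infty}\ \sup_{u\in\mathcal F,\ t\ge0}\|\nabla v_+(t)\|_{L^2(|x|\ge R)}=0.\tag{5.3}$$

*Step 2: the gradients are precompact.* By (2.2), for $0<\delta\le1$,
$$\|\nabla v_+(t)-e^{-i\delta\Delta}\nabla v_+(t+\delta)\|_2\le C\delta^\theta.$$
Using (5.3) at times $t$ and $t+\delta$, we obtain
$$\nabla v_+(t)=1_{B_R}e^{-i\delta\Delta}1_{B_R}\nabla v_+(t+\delta)+O(\delta^\theta)+o_{R\to\infty}(1)$$
in $L^2$, uniformly in $u$ and $t\ge0$. The operator $1_{B_R}e^{-i\delta\Delta}1_{B_R}$ has a bounded, compactly supported kernel, so it is compact. The gradients therefore form a totally bounded subset of $L^2$. Since $v_+$ is bounded in $L^2$, the Gagliardo–Nirenberg inequality gives precompactness in $X$.

*Step 3: low frequencies when $d\ge5$.* We use the double Duhamel argument, as in [T2]. The Bernstein and dispersive estimates give
$$\big|\langle P_\rho e^{-is\Delta}N(t+s),P_\rho e^{is'\Delta}N(t-s')\rangle\big|\le C\min\big(\rho^{-\sigma},(s+s')^{-\sigma}\big).$$
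Integrate over $s,s'\ge0$, taking the two weak limits in (2.4) successively. Since $\sigma>2$,
$$|\langle P_\rho v_+(t),P_\rho v_-(t)\rangle|\le C\rho^{2-\sigma}.$$
Consequently,
$$\|P_\rho v_+(t)\|_2^2\le C\rho^{2-\sigma}+2A\|P_\rho(f_--f_+)\|_2.$$
The right side tends to zero as $\rho\to\infty$, uniformly in $u$ and $t$. Together with $\|(1-P_\rho)f\|_2\le\rho^{1/2}\|\nabla f\|_2$ and Step 2, this gives precompactness in $L^2$. ∎

## 6. Universal bounds and proof of Theorem 1(a), (b)

For real $a$ with $\nabla a\in W^{2,\infty}$, the virial identity is

$$\frac d{dt}\operatorname{Im}\int\bar u\,\nabla a\cdot\nabla u=\mathcal V_a(u):=B_a(u)-\int\nabla a\cdot\nabla V\,|u|^2+\frac{p-1}{p+1}\int\Delta a\,|u|^{p+1},\tag{6.1}$$

where
$$B_a(u)=\int2D^2a(\nabla u,\nabla\bar u)+\nabla\Delta a\cdot\operatorname{Re}(\bar u\nabla u).$$
This is standard for test functions $a$; see [T3, §1]. It extends to our class by truncation and mollification. The form $B_a$ is continuous on $H^1$.

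The quantity differentiated in (6.1) is bounded in time. Therefore

$$\inf_{t\ge0}\mathcal V_a(u(t))\le0.\tag{6.2}$$

**Lemma 6.1.** *Suppose also that $a$ is radial and smooth off the origin, with $g=\partial_ra\ge0$. Let $u\in C_c^\infty(\mathbb R^d\setminus\{0\})$ and $w=r^{(d-1)/2}u$. Then*
$$B_a(u)\ge\int_{S^{d-1}}\!\int_0^\infty2g'|w_r|^2+\Big(\frac{(d-1)(d-3)}2\frac g{r^3}-\frac{g'''}2\Big)|w|^2\,dr\,d\omega.$$

*Proof.* Put $k=(d-1)/2$. We have $D^2a(\nabla u,\nabla\bar u)\ge g'|u_r|^2$, $\Delta a=g'+2kg/r$ and $r^ku_r=w_r-kw/r$. The integrand of $B_a$, multiplied by $r^{d-1}$, is therefore at least
$$2g'|w_r|^2+\Big(\frac{g''}2-\frac{kg'}r-\frac{kg}{r^2}\Big)\partial_r|w|^2+\Big(\frac{2k^2g}{r^3}-\frac{kg''}r\Big)|w|^2.$$
Integrate the middle term by parts, and use $2k(k-1)=(d-1)(d-3)/2$. ∎

**Proposition 6.2.** *The set $\mathcal K$ is bounded in $X$. If $d\ge5$, it is bounded in $H^1$.*

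*Proof.* In this proof, $C$ depends only on $d,p,V$. Let $u(0)\in\mathcal K$. Then $u=v_+$, so Proposition 5.1 applies to the forward orbit of $u$.

*Energy.* Take $a=R^2\zeta(x/R)$, where $\zeta\in C_c^\infty$ equals $|x|^2/2$ on the unit ball. By precompactness in $X$, as $R\to\infty$,
$$\mathcal V_a(u(t))=2\|\nabla u\|_2^2+\frac{d(p-1)}{p+1}\int|u|^{p+1}-\int x\cdot\nabla V\,|u|^2+o(1),$$
uniformly in $t\ge0$. The main term equals
$$4E(u)+\int\Big(\frac{d(p-1)-4}{p+1}|u|^{p+1}-(2V+x\cdot\nabla V)|u|^2\Big).$$
Since $d(p-1)>4$, Young's inequality bounds the last integral below by $-C$. Apply (6.2), then let $R\to\infty$. This gives $E(u)\le C$.

Young's inequality also gives, for every $f\in H^1$,

$$\tfrac12\|\nabla f\|_2^2+\tfrac1{2(p+1)}\|f\|_{p+1}^{p+1}\le E(f)+C.\tag{6.3}$$

Thus $\|u(t)\|_X\le C$ for all $t$.

*Mass, for $d\ge5$.* Choose a smooth nondecreasing function $\gamma$, equal to $r^3$ on $[0,1]$ and constant on $[2,\infty)$. Take $\partial_ra=g=R^3\gamma(r/R)$. Then $g'\ge0$, $0\le g\le Cr^3$ and $|g'''|\le C$.

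For $r\le R$, the coefficient of $|w|^2$ in Lemma 6.1 is $\frac{(d-1)(d-3)}2-3\ge1$. Hence
$$B_a(u)\ge\int_{|x|\le R}|u|^2-C\int_{|x|>R}|u|^2.$$
This extends to $H^1$ by density of $C_c^\infty(\mathbb R^d\setminus\{0\})$.

The nonlinear term in (6.1) is nonnegative. The potential term has modulus at most
$$C\int|x|^3|\nabla V||u|^2\le C\|u\|_{p+1}^2\le C.$$
Thus (6.2) gives
$$M(u)\le C+C\sup_{t\ge0}\int_{|x|>R}|u(t)|^2.$$
By precompactness in $L^2$, the last term vanishes as $R\to\infty$. ∎

**Proof of Theorem 1(a), (b).** By Proposition 6.2, all solutions starting in $\mathcal K_\mu$ belong to one family $\mathcal F(A,0,0)$. By Proposition 5.1, $\mathcal K_\mu$ is precompact in $X$, and in $H^1$ if $d\ge5$. Lemma 2.2, with $t_n=0$ and $x_n=0$, shows that it is weakly sequentially closed in $H^1$. Hence it is compact. If $d\ge5$, Proposition 6.2 gives $\mathcal K=\mathcal K_\mu$ for some $\mu$.

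Let $u$ be any solution, and let $t_n\to+\infty$. Both sequences $e^{it_n\Delta}u_\pm$ converge weakly to zero. By Lemma 2.2, along a subsequence,
$$u(t_n)\rightharpoonup\phi\in\mathcal K_{M(u)}.$$
Then $v_+(t_n)\rightharpoonup\phi$. Proposition 5.1 makes this convergence strong in $X$, and in $H^1$ if $d\ge5$. This proves both attraction statements.

Finally, $e^{it_n\Delta}u_+$ tends to zero weakly in $H^1$ and strongly in $L^{p+1}$. Therefore
$$E(u)=\lim_nE(e^{it_n\Delta}u_++\phi)=\tfrac12\|\nabla u_+\|_2^2+E(\phi).$$
By Proposition 6.2, $|E(\phi)|\le C(d,p,V)$. ∎

## 7. Proof of Theorem 1(c)

A small multiple of an eigenfunction with negative eigenvalue has negative energy. Hence there is $c>0$ such that $\inf_{H^1}(E+\frac\omega2M)\le-c$ for all small $\omega>0$.

This functional is coercive by (6.3). It is weakly lower semicontinuous because $\int V|f|^2$ is weakly continuous on $H^1$. It therefore has a minimizer $\Phi_\omega\ge0$, which satisfies
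$$-\Delta\Phi_\omega+V\Phi_\omega+\Phi_\omega^p+\omega\Phi_\omega=0,\qquad \int V\Phi_\omega^2\le-2c,\qquad \|\Phi_\omega\|_X\le C.$$
The standing wave $e^{i\omega t}\Phi_\omega$ solves (1.1), and $\Phi_\omega\in\mathcal K$.

We claim that $\|\Phi_\omega\|_2\to\infty$ as $\omega\to0$. Otherwise, a subsequence converges weakly in $H^1$ to some $\Phi\ge0$ with
$$\Delta\Phi=V\Phi+\Phi^p,\qquad \int V\Phi^2\le-2c.$$
Elliptic regularity and the strong maximum principle give $\Phi\in C^2$ and $\Phi>0$.

Put $b=r^{-d/2}\ell(r)$, where $\ell(r)=(\log r)^{-1/2}$ and $r>1$. Since $d\le4$,
$$\Delta b=r^{-d/2}\Big(\frac{d(4-d)}{4r^2}\ell-\frac{\ell'}r+\ell''\Big)\ge\frac b{2r^2\log r}.$$
Since $d(p-1)/2>2$, there is $R$ such that $\Delta b\ge|V|b+b^p$ for $r\ge R$.

Choose $0<\epsilon\le1$ with $\epsilon b\le\Phi$ on $r=R$. If $z=\epsilon b-\Phi$ were positive somewhere in $r>R$, it would attain a positive interior maximum, because $b\to0$ at infinity. At that point,
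$$0\ge\Delta z\ge|V|z+(\epsilon b)^p-\Phi^p>0,$$
which is impossible. Thus $\Phi\ge\epsilon b$ for $r\ge R$. But $b\notin L^2(|x|\ge R)$, contradicting $\Phi\in L^2$. This proves the claim.

For every $f\in L^2$,
$$\|e^{i\omega t}\Phi_\omega-e^{it\Delta}f\|_2^2\to\|\Phi_\omega\|_2^2+\|f\|_2^2\qquad(t\to\infty).$$
So no bounded subset of $L^2$ attracts all these solutions. ∎

## 8. Proof of Theorem 2

*Step 1: the weight.* Let $h$ solve the Volterra equation
$$h(r)=1+\int_r^\infty(s-r)W(s)h(s)\,ds,\qquad r\ge0.$$
Then $h''=Wh$. Since $W\ge0$, the function $h$ is bounded, nonincreasing and at least $1$. Set
$$g=h^{-2},\qquad y=-h'/h\ge0,\qquad g_0=g(0)>0.$$
We have $g_0\le g\le1$, $g'=2gy\ge0$ and $y'=y^2-W$. Differentiating,
$$g'''=g(24y^3-16yW-2W'),\qquad (g'y)'=g(8y^3-4yW).$$
It follows that
$$-\tfrac12g'''-gW'=g(8yW-12y^3)=2g'y^2-2(g'y)'.$$
Hence, for $w\in C_c^\infty(0,\infty)$, we have the exact identity

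$$\int_0^\infty2g'|w'|^2-\big(\tfrac12g'''+gW'\big)|w|^2\,dr=2\int_0^\infty g'|w'+yw|^2\,dr.\tag{8.1}$$

Put $\beta(x)=\int_0^{|x|}(g-g_0)\,dr$. The function $(g(r)-g_0)/r$ is smooth up to $r=0$, and $g,g',g''$ are bounded. Thus $\nabla\beta\in W^{2,\infty}$. Also, $\partial_r\beta\ge0$ and $\Delta\beta\ge0$.

Apply Lemma 6.1 to $\beta$, dropping the nonnegative term containing $(d-1)(d-3)$. By (8.1) and (1.2),

$$B_\beta(u)\ge\int gW'|u|^2\ge\int g\,\partial_rV\,|u|^2.\tag{8.2}$$

By density, this holds for all $u\in H^1$.

*Step 2: a Morawetz estimate.* Let $r_\epsilon=(|x|^2+\epsilon^2)^{1/2}$. This function is convex, $\Delta r_\epsilon\ge(d-1)/r_\epsilon$, and
$$-\Delta^2r_\epsilon=\frac{(d-1)(d-3)}{r_\epsilon^3}+\frac{6(d-3)\epsilon^2}{r_\epsilon^5}+\frac{15\epsilon^4}{r_\epsilon^7}\ge0.$$
Thus $B_{r_\epsilon}\ge0$.

Take $a=g_0r_\epsilon+\beta$. Then $\partial_ra=g-g_0(1-r/r_\epsilon)\in[0,1]$. By (8.2),
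$$\mathcal V_a(u)\ge g_0\frac{(d-1)(p-1)}{p+1}\int\frac{|u|^{p+1}}{r_\epsilon}-g_0\int\Big(1-\frac r{r_\epsilon}\Big)|\nabla V||u|^2.$$
Integrate (6.1) over a bounded time interval and let $\epsilon\to0$. The last term vanishes by dominated convergence. Letting the interval increase to $\mathbb R$ gives

$$\int_{\mathbb R}\int_{\mathbb R^d}\frac{|u|^{p+1}}{|x|}\,dx\,dt\le C_{d,p}\,h(0)^2A^2.\tag{8.3}$$

*Step 3: scattering.* Let $t_n\to+\infty$, and let $U$ be a weak limit of $u(t_n+\cdot)$, as in Lemma 2.2. By (8.3), lower semicontinuity and Fatou's lemma, $U$ vanishes on $[0,1]$. Thus $u(t)\rightharpoonup0$, and so $v_+(t)\rightharpoonup0$. Proposition 5.1 gives

$$\|\nabla v_+(t)\|_2\to0.\tag{8.4}$$

By Gagliardo–Nirenberg and the decay of the free wave, $\|u(t)\|_{q_c}\to0$.

By (1.2), $V-W(|x|)$ is nonincreasing along rays. It tends to zero at infinity, so $V\ge W(|x|)\ge0$. The Strichartz estimates for $e^{it(\Delta-V)}$ therefore apply, and give
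$$\|u\|_{L^2([T,T'];L^{2^*})}\le CA+C\sup_{t\ge T}\|u(t)\|_{q_c}^{p-1}\,\|u\|_{L^2([T,T'];L^{2^*})}.$$
For large $T$ we absorb the last term, and obtain $u\in L^2([T,\infty);L^{2^*})$. By Hölder's inequality, $N(u)\in L^2([T,\infty);L^{2_*})$.

The free Strichartz estimates now show that $e^{-it\Delta}u(t)$ converges strongly in $L^2$, necessarily to $u_+$. Together with (8.4), this is scattering in $H^1$. Negative times follow by time reversal. Finally, $M(u)=M(u_+)$, so $\mathcal K=\{0\}$. ∎
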